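\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ath}{\operatorname{artanh}}
\newcommand{\ach}{\operatorname{arcosh}}

\begin{document}

\title{Long-time asymptotics for the defocusing\\ integrable discrete nonlinear Schr\"odinger equation\\ with square summable initial values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the long-time asymptotics, in $\ell^2$ on the whole lattice, of every square summable solution of the defocusing Ablowitz-Ladik equation with $|R_n|<1$. The solution splits into two waves, whose amplitudes and phases are given by closed formulas. The phases contain a new term, built from the transmission coefficients of the tails of the initial value. The classical Zakharov-Manakov formula is recovered when $\log(2+|n|)R_n(0)\in\ell^2$, and this weight is optimal.
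\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the defocusing integrable discrete nonlinear Schr\"odinger equation (IDNLS) of Ablowitz and Ladik (\cite{AL, APT}),
\begin{equation}
i\frac{d}{dt}R_n+(R_{n+1}-2R_n+R_{n-1})-|R_n|^2(R_{n+1}+R_{n-1})=0,\quad n\in\mathbb Z.
\label{eq:IDNLS}
\end{equation}
It conserves $-\sum\log(1-|R_n|^2)$, and so its natural phase space is
\[
\X=\{R\in\ell^2(\mathbb Z);\ |R_n|<1\text{ for all }n\}.
\]

Yamane \cite{Y1} applied the nonlinear steepest descent method of Deift and Zhou \cite{DZ} to initial values in $\X$ with $\sum|n|^{10}|R_n(0)|<\infty$. He showed that in $|n|\le(2-V_0)t$ the solution is, up to $O(t^{-1}\log t)$, a sum of two waves $C_jt^{-1/2}e^{-i(p_jt+q_j\log t)}$ of Zakharov-Manakov type (\cite{ZM}). Other regions were treated in \cite{Y2}. M.~Chen, Fan and He \cite{CFH} weakened the hypothesis to $\sum n^2|R_n(0)|^2<\infty$, with the error $O(t^{-3/4})$. Stewart \cite{St} studied small localized solutions. All these results require a weight. On $\X$ itself the reflection coefficient need not be continuous, its modulus need not stay away from $1$, and it does not even determine the potential (\cite{VY, TT, BG}).

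The closest earlier work on unweighted data is that of X.~Chen \cite{Ch} on the continuous defocusing NLS. For every $L^2$ datum he identifies the asymptotic amplitude and proves strong asymptotics along rays. His phase is obtained by solving a family of auxiliary inverse problems and selecting among them. He shows that it agrees with the classical phase for data in $H^{1,1}$, and that the classical formula fails for some datum in $L^1\cap L^2$.

Here we treat all of $\X$ and \textit{compute the phase}. In outline (precise statements are in \S\ref{sec:main}),
\[
R_n(t)=\sum_{j=1}^2C_jt^{-1/2}e^{-i(p_jt+\Theta_t(\xi_j)+\Omega_t(\xi_j))}+o_{\ell^2(\mathbb Z)}(1),
\]
where $\xi_1,\xi_2$ are the saddle points and the sum is absent for $|n|\ge2t$. The term $\Theta_t$ is the usual singular integral of the scattering data, truncated at the distance $t^{-1/2}$. The term $\Omega_t$ is new. It is an explicit integral of the transmission coefficients of \textit{the tails of the initial value}. From this formula we deduce two sharp thresholds. The term $\Omega_t$ is negligible if $\sum_{|n|\ge N}|R_n(0)|^2=o(1/\log N)$, and $o$ cannot be replaced by $O$. The Zakharov-Manakov formula holds if $\log(2+|n|)R_n(0)\in\ell^2$, and no weight of smaller order suffices.

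Our error is $o(1)$ in $\ell^2$, the norm in which the solution has size one. We do not sharpen the pointwise errors of \cite{Y1, CFH} for localized data. Pointwise estimates of that kind are false on $\X$ (Remark~\ref{rem:decay}).

The proof uses no deformation of contours. Its main new ingredient is a comparison principle for the entropy function of Bessonov and Denisov \cite{BD}. It shows that the entropy travels with the group velocity, with errors that are summable over all the scales between $t^{-1/2}$ and $1$ (\S\S\ref{sec:entropy}--\ref{sec:far}). The local part of the proof (\S\S\ref{sec:scaling}--\ref{sec:reconst}) shares three ideas with \cite{Ch}: rescaling at almost every point, compactness by a harmonic majorant, and the use of the conserved mass to obtain strong convergence. Testing by wave packets comes from Ifrim and Tataru \cite{IT}.

\section{Scattering transform for square summable data}

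Set $q_n(t)=e^{2it}R_n(t)$, so that $\dot q_n=i(1-|q_n|^2)(q_{n+1}+q_{n-1})$. This is an ODE in $\ell^2$ whose right-hand side is Lipschitz on bounded sets. By the conservation law it defines a global continuous flow on $\X$. By Gronwall's inequality the flow preserves $\X\cap\ell^1$.

Let $\D$ be the unit disc, $\T$ its boundary and $\omega_z$ the harmonic measure on $\T$ seen from $z\in\D$. Functions of $e^{i\theta}$ are also regarded as functions of $\theta$. Their norms $\|\cdot\|_p$ refer to $d\theta/2\pi$, and $|\theta-\xi|$ is the distance modulo $2\pi$. For $q\in\X$, an interval $I\subset\mathbb R$ and $z\in\T$, set
\begin{equation}
\begin{bmatrix}\bar a_I&b_I\\ \bar b_I&a_I\end{bmatrix}
=\prod_{k\in I\cap\mathbb Z}\frac1{\sqrt{1-|q_k|^2}}
\begin{bmatrix}1&q_kz^k\\ \bar q_kz^{-k}&1\end{bmatrix},
\label{eq:product}
\end{equation}
with $k$ increasing from left to right. We quote the following facts from \cite{TT}. See also \cite{BG}.

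\begin{proposition}\label{prop:NLFT}
The product converges in measure, and $|a_I|^2-|b_I|^2=1$.
\begin{enumerate}
\item[(i)] $a_I$ is an outer function in $\D$, $a_I(0)>0$, and
\[
\bigl\|\log|a_I|^2\bigr\|_1=-\sum_{k\in I}\log(1-|q_k|^2).
\]
\item[(ii)] Convergence in $\X$ implies convergence of $a_I$ and $b_I$ in measure and of $\log|a_I|$ in $L^1$.
\item[(iii)] $f_n=z^{-n}b_{[n,\infty)}/a_{[n,\infty)}$ extends to an analytic map $\D\to\D$, the Schur function with parameters $q_n,q_{n+1},\dots$.
\end{enumerate}
\end{proposition}

Write $a=a_{\mathbb R}$, $b=b_{\mathbb R}$ and $g_n=z^n\bar b_{(-\infty,n)}/a_{(-\infty,n)}$. The reflection $q_k\mapsto\bar q_{-k}$ transposes the product. It preserves $a$, and $g_n/z$ is the function $f_{1-n}$ of the reflected sequence.

Under the flow, $a$ is constant and $b$ is multiplied by $e^{2it\cos\theta}$. This is classical for finitely supported initial values (\cite[Chap.~3]{APT}), and it extends to $\X$ by (ii). We define
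\[
r=b/\bar a\ \text{ at }t=0,\qquad w=\log|a|^2,\qquad \nu=w/2\pi .
\]
Thus $w$ is nonnegative and harmonic in $\D$, and $w=-\log(1-|r|^2)\in L^1$ on $\T$. The reflection coefficient of \cite{Y1} is $\zeta\mapsto\zeta r(\zeta^2)$. Set
\[
\varphi_n(\theta)=2t\cos\theta-n\theta,\qquad\rho_n=re^{i\varphi_n}.
\]
To the sequence $q(t)$ we attach the analytic functions
\[
A_n=a_{[n,\infty)},\quad B_n=f_nA_n,\quad \tilde A_n=a_{(-\infty,n)}/a,\quad\tilde B_n=g_n\tilde A_n .
\]
The time is shown as a superscript when necessary. Splitting \eqref{eq:product} at $n$ gives
\begin{equation}
a=a_{(-\infty,n)}\,a_{[n,\infty)}\,(1+f_ng_n).
\label{eq:split}
\end{equation}
Solving the same splitting for its left factor, we see that the four functions satisfy the following Riemann-Hilbert problem with $\rho=\rho_n$:
\begin{equation}
\tilde A=\bar A-\bar\rho B,\quad\tilde B=\bar\rho A-\bar B\ \text{ on the boundary},\qquad A\tilde A+B\tilde B=1 .
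\label{eq:RH}
\end{equation}
Splitting off a single factor gives
\begin{equation}
A_n=\frac{A_{n+1}+\bar q_nzB_{n+1}}{\sqrt{1-|q_n|^2}},\qquad
B_n=\frac{q_nA_{n+1}+zB_{n+1}}{\sqrt{1-|q_n|^2}} .
\label{eq:rec}
\end{equation}

\section{Main result}\label{sec:main}

We always assume $t\ge4$, and we set
\[
\sigma=t^{-1/2},\quad z_\theta=(1-\sigma)e^{i\theta},\quad v(\theta)=-2\sin\theta,\quad\kappa=v',\quad\varepsilon=\operatorname{sgn}\kappa .
\]
Since $\varphi_n'=tv-n$, there are two saddle points $\xi$ and $\xi^*=\pi-\xi$ when $|n|<2t$. The tails of \textit{the initial value} enter through
\[
T_m=\begin{cases}\log|a_{[m,\infty)}|^2&(m\ge0),\\ -\log|a_{(-\infty,m)}|^2&(m<0),\end{cases}
\qquad
\tau(N)=-\sum_{|k|\ge N}\log(1-|R_k(0)|^2),
\]
where $m$ and $N\ge0$ are real. Define
\begin{align}
W&=\sqrt w\,\frac r{|r|}\exp\Bigl(i\varepsilon\bigl[\nu\log|\kappa|-\arg\Gamma(1+i\nu)\bigr]\Bigr)\quad(W=0\text{ if }r=0),\\
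\Theta_t(\xi)&=\int_{v(\theta)>v(\xi),\ |\theta-\xi|>\sigma}\nu(\theta)\cot\frac{\xi-\theta}2\,d\theta,\\
\Omega_t(\xi)&=\frac1{2\pi}\int_{|\theta-\xi|>\sigma}T_{t(v(\xi)-v(\theta))}(z_\theta)\cot\frac{\xi-\theta}2\,d\theta,\\
U_t&=We^{-i\Theta_t-i\Omega_t}.
\end{align}
Only the direct scattering transform of $R(0)$ is involved in these definitions. For $U\in L^2(\T)$ and real $x$, set
\[
(\mathcal S_tU)(x)=\sum_{\xi:\ tv(\xi)=x}\frac{e^{i\varphi_{\lfloor x\rfloor}(\xi)+i\varepsilon(\xi)\pi/4}}{\sqrt{2\pi t|\kappa(\xi)|}}\,U(\xi)\quad\text{if }|x|<2t,
\]
and $(\mathcal S_tU)(x)=0$ otherwise. We use a real variable $x$ because $r$ is defined only almost everywhere. Finally, the Fourier profile of the solution is
\[
V_t(\xi)=e^{2it(1-\cos\xi)}\sum_nR_n(t)e^{in\xi}.
\]

\begin{theorem}\label{thm:main}
For every $R(0)\in\X$, the solution of \eqref{eq:IDNLS} satisfies, as $t\to\infty$,
\begin{gather}
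\|V_t-U_t\|_2\to0,\label{eq:Fourier}\\
\int_{\mathbb R}\bigl|R_{\lfloor x\rfloor}(t)-e^{-2it}(\mathcal S_tU_t)(x)\bigr|^2dx\to0.\label{eq:physical}
\end{gather}
In particular, $R_n(t)-e^{-2it}\int_n^{n+1}\mathcal S_tU_t\,dx$ tends to $0$ in $\ell^2(\mathbb Z)$.
\end{theorem}

To compare this with the classical formula, set
\[
\Psi_t(\xi)=\int_{v(\theta)>v(\xi),\ |\theta-\xi|>\sigma}\bigl(\nu(\theta)-\nu(\xi)\bigr)\cot\frac{\xi-\theta}2\,d\theta .
\]
The arc $\{v>v(\xi)\}$ leaves $\xi$ in the direction $\varepsilon(\xi)$, and its chord has length $|\kappa(\xi)|$. Integrating the cotangent, we get almost everywhere
\begin{equation}
\Theta_t=-\varepsilon\nu\log(t\kappa^2)+\Psi_t+o(1).
\label{eq:ThetaPsi}
\end{equation}

\begin{theorem}\label{thm:sharp}
Let $R(0)\in\X$.
\begin{enumerate}
\item[(i)] If $\tau(N)=o(1/\log N)$, then $\Omega_t\to0$ in measure, and it can be omitted in Theorem~\ref{thm:main}.
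\item[(ii)] If $\sum\log^2(2+|n|)|R_n(0)|^2<\infty$, then $\Psi_t$ has a limit $\Psi$ in measure, and Theorem~\ref{thm:main} holds with $U_t$ replaced by $We^{-i\Psi}(t\kappa^2)^{i\varepsilon\nu}$.
\end{enumerate}
Both conditions are optimal in the following sense.
\begin{enumerate}
\item[(iii)] There is $R(0)\in\X\cap\ell^1$ with $\tau(N)=O(1/\log N)$ for which \eqref{eq:Fourier} becomes false if $\Omega_t$ is omitted.
\item[(iv)] If $\varpi(n)\ge1$ and $\liminf_{n\to\infty}\varpi(n)/\log n=0$, there is $R(0)\in\X$ with $\sum\varpi(|n|)|R_n(0)|<\infty$ for which $t^{-i\varepsilon\nu}V_t$ has no limit in $L^2$.
\end{enumerate}
\end{theorem}

The two theorems are proved in \S\ref{sec:reconst} and \S\ref{sec:log} respectively.

\begin{remark}\label{rem:decay}
By \eqref{eq:Fourier}, $\frac12\sum|R_n(t)|^4\le\tau(0)-\|V_t\|_2^2\to0$. Thus every solution in $\X$ decays uniformly. The decay need not be $O(t^{-1/2})$, even in $|n|\le t$. To see this, take an integrable $w\ge1$ which is essentially unbounded near $0$ and bounded near $\pi$. By Szeg\H o's theorem, the Schur parameters of the outer function with modulus $(1-e^{-w})^{1/2}$ form an initial value in $\X$ with this $w$. Then \eqref{eq:physical} forces $t^{1/2}\sup_{|n|\le t}|R_n(t)|\to\infty$.
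\end{remark}

\section{Entropy and a comparison principle}\label{sec:entropy}

For $z\in\D$, set
\[
K_n=\log(|A_n|^2-|B_n|^2),\quad e_n=K_n-K_{n+1},\quad p_n=-\log\bigl[(1-|f_n|^2)(1-|g_n|^2)\bigr].
\]
The function $K_n$ is a form of the entropy of \cite{BD}, where its expansion in Schur iterates was found.

\begin{lemma}\label{lem:entropy}
We have $e_n\ge0$, $0\le K_n\le w$ and $\sum_np_n(z)\le2w(z)/(1-|z|^2)$. At $t=0$, for real $m$ and $k=\lceil m\rceil$,
\begin{equation}
|K_k-1_{m<0}\,w-T_m|\le2p_k,\qquad\int|T_m(z_\theta)|\,d\theta\le2\pi\tau(|m|).
\label{eq:KT}
\end{equation}
\end{lemma}

\begin{proof}
The bounded subharmonic function $|A_n|^{-2}+|f_n|^2$ equals $1$ on $\T$, whence $K_n\ge0$. By \eqref{eq:rec}, $|A_n|^2-|B_n|^2=|A_{n+1}|^2-|zB_{n+1}|^2$. Bernoulli's inequality then gives
\[
e_n=\log\frac{1-|zf_{n+1}|^2}{1-|f_{n+1}|^2}\ge-(1-|z|^2)\log(1-|f_{n+1}|^2).
\]
Since $K_n\le\log|A_n|^2\to w$ as $n\to-\infty$, monotonicity gives $K_n\le w$ and $\sum e_n\le w$. This bounds the part of $\sum p_n$ containing $f_n$. The other part is bounded by reflection. The first inequality in \eqref{eq:KT} follows from \eqref{eq:split} and
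\[
\bigl|\log|1+f_kg_k|^2\bigr|\le-2\log(1-|f_kg_k|)\le p_k .
\]
The second follows from Proposition~\ref{prop:NLFT}(i).
\end{proof}

The next lemma compares two entropies. It rests on an extremal problem of the kind studied in \cite{AAK, VY}.

\begin{lemma}\label{lem:compare}
Assume $R(0)\in\X\cap\ell^1$. Let $(\rho,K)$ and $(\rho',K')$ be the pairs $(\rho_n,K_n)$ at two arbitrary sites and times. Suppose that an arc $J$ and $E\in H^\infty(\D)$ satisfy
\begin{equation}
\rho'=\rho E/|E|\text{ and }0<|E|\le1\text{ on }J,\qquad|E|\le e^{-w}/4\text{ on }\T\setminus J .
\label{eq:E}
\end{equation}
Then $K'(z)\ge K(z)+\int\log|E|\,d\omega_z$ for all $z\in\D$.
\end{lemma}

\begin{proof}
All the functions in \eqref{eq:RH} are now bounded. For $h=(h_1,h_2)\in(H^\infty)^2$, consider the nonnegative real quadratic form
\[
Q_\rho(h)=|h_1|^2+|h_2|^2-2\re(\bar\rho h_1h_2).
\]
Fix $z$, and set $\alpha=B(z)/A(z)$ and $h^0=(A-\bar\alpha B,\,B-\alpha A)$. We claim that
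\begin{equation}
|h_1(z)|^2\le e^{K(z)}\int Q_\rho(h)\,d\omega_z\quad\text{if }h_2(z)=0,
\label{eq:extremal}
\end{equation}
with equality for $h=h^0$. By \eqref{eq:RH}, the polarization of $Q_\rho$ at $(h,h^0)$ is
\[
\re\bigl[h_1(\tilde A+\alpha\tilde B)-h_2(\tilde B+\bar\alpha\tilde A)\bigr].
\]
Its $\omega_z$-integral is $\re[h_1(z)/A(z)]$. In particular $\int Q_\rho(h^0)\,d\omega_z=1-|\alpha|^2$. Since $Q_\rho$ is invariant under $h\mapsto(e^{is}h_1,e^{-is}h_2)$, the Schwarz inequality proves the claim.

Write $E=IO^2$ with $I$ inner and $O$ outer, and set $h=(Oh^0_1,\,IOh_2^0)$. On $J$ we have $Q_{\rho'}(h)=|E|Q_\rho(h^0)$. Off $J$,
\[
Q_{\rho'}(h)\le2|E|\bigl(|h_1^0|^2+|h_2^0|^2\bigr)\le\frac{2|E|}{1-|r|}Q_\rho(h^0)\le4e^w|E|\,Q_\rho(h^0).
\]
Hence $Q_{\rho'}(h)\le Q_\rho(h^0)$ on $\T$. Now \eqref{eq:extremal} for $\rho'$ gives $e^{K'(z)}\ge|O(z)|^2e^{K(z)}$.
\end{proof}

\section{Multipliers and transport of entropy}

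We fix a smooth function $0\le\chi\le1$, supported in $(-1,1)$ and equal to $1$ on $[-1/2,1/2]$.

\begin{proposition}\label{prop:transport}
There is an absolute constant $0<c_0<1/100$, and for every $\Lambda\ge1$ a constant $C_\Lambda$, with the following property. Let $R(0)\in\X$, $n,k\in\mathbb Z$ and $\theta_1\in\mathbb R$. Set $M=|k-n+tv(\theta_1)|$ and $\ell=c_0M/t$. Assume
\begin{equation}
C_\Lambda\sqrt t\le M\le5t,\qquad\int_{-\pi}^\pi w(\theta_1+s)\frac{\ell\,ds}{\ell^2+s^2}<\Lambda .
\label{eq:hyp}
\end{equation}
Then, at the point $z_{\theta_1}$,
\begin{align*}
K_n^t&\ge K_k^0-C_\Lambda\sqrt t/M\quad\text{if }k>n-tv(\theta_1),\\
K_n^t&\le K_k^0+C_\Lambda\sqrt t/M\quad\text{if }k<n-tv(\theta_1).
\end{align*}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:NLFT}(ii) and the continuity of the flow, we may assume that $R(0)$ is finitely supported. Then $w$ is continuous. Set $\psi=\pm(2t\cos\theta+(k-n)\theta)$, with the sign for which $\psi'(\theta_1)=M$. We have $\rho_n^t=\rho_k^0e^{i\psi}$ in the first case and $\rho_k^0=\rho_n^te^{i\psi}$ in the second.

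Translate $\theta$ so that $\theta_1=0$. By Lemma~\ref{lem:compare}, it is enough to find $J$ and $E\in H^\infty$ such that $0<Ee^{-i\psi}\le1$ on $J$, $|E|\le e^{-w}/4$ off $J$, and
\begin{equation}
-\int\log|E|\,d\omega_{1-\sigma}\le C\sqrt t/M.
\label{eq:goal}
\end{equation}
In this proof $C$ depends only on $\Lambda$. Notice that $\ell\le1/20$.

\textit{Step 1: a function which is positive on $J$ and small off $J$.}
Set $x=\tan(\theta/2)$ and $J=\{|x|<c\}$, where $\ell\le c\le2\ell$. Let $u>0$ solve the Dirichlet problem in the Riemann sphere slit along $\T\setminus J$, with the boundary value $w+\log4$. The arcsine law in the variable $c/x$ gives, at the point $z=1$,
\[
u(1)=\int_{|x|>c}(w+\log4)\frac{c\,dx}{\pi|x|\sqrt{x^2-c^2}} .
\]
The average of this kernel over $c\in[\ell,2\ell]$ is at most $C\ell/(\ell^2+x^2)$. By \eqref{eq:hyp} we can therefore choose $c$ so that $u(1)\le C$. The disc $|z-1|<1.9\ell$ does not meet the slit. Harnack's inequality and interior estimates give
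\[
u(1-\ell)\le C,\qquad|\partial_\theta^ju(e^{i\theta})|\le C\ell^{-j}\quad(|\theta|\le\ell,\ j\le3).
\]
Since $u(1/\bar z)=u(z)$, the normal derivative of $u$ vanishes on $J$. Hence its conjugate $\tilde u$ in $\D$ can be chosen to vanish on $J$. The function $G=e^{-u-i\tilde u}\in H^\infty$ is positive on $J$ and has modulus $e^{-w}/4$ off $J$. Notice that $\{|\theta|\le\ell\}\subset J\subset\{|\theta|<4\ell\}$.

\textit{Step 2: an almost analytic factor.}
Set $N=\lceil M\rceil$ and
\begin{gather*}
\mu=e^{\chi(\theta/\ell)u},\qquad\psi_1=\chi\Bigl(\frac\theta{8\ell}\Bigr)\bigl(\psi(\theta)-\psi(0)-N\theta\bigr),\\
F=\mu e^{i\psi_1},\qquad P=e^{i\psi(0)}z^NF .
\end{gather*}
Then $P=\mu e^{i\psi}$ on $J$, $|P|=1$ off $J$, and $F=1$ for $|\theta|\ge8\ell$. For $|\theta|\le8\ell$ we have $|\psi'-N|\le1+16c_0M$. Hence $|\psi_1'|\le N/2$ if $c_0$ is small and $M$ is large. Moreover $|\psi_1^{(j)}|\le CN\ell^{1-j}$ for $j\le4$.

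For $j>N$, integrate $\int\mu e^{i(\psi_1+j\theta)}d\theta$ by parts three times. After the first integration the amplitude is supported in $|\theta|\le8\ell$, so that $|\hat F(-j)|\le C\ell(j\ell)^{-3}$. Let $P_-$ be the part of $P$ with negative frequencies, and let $\|\cdot\|_{\mathcal W}$ be the $\ell^1$ norm of the Fourier coefficients. We obtain $\|P_-\|_{\mathcal W}\le C(N\ell)^{-2}$. By the Schwarz inequality,
\[
\|1/P\|_{\mathcal W}\le1+CN^{1/2}\|1/F-1\|_2+CN^{-1/2}\|(1/F)'\|_2\le C(N\ell)^{1/2}.
\]
Since $N\ell\ge c_0M^2/t$, it follows that
\[
\delta:=\|P_-/P\|_{\mathcal W}\le C(N\ell)^{-3/2}\le C\sqrt t/M\le1/2,
\]
provided that $C_\Lambda$ is large.

\textit{Step 3: correction of the phase.}
The function $L=\log(1-P_-/P)$ satisfies $\|L\|_{\mathcal W}\le2\delta$. There is an analytic $H$ with $\im H=\im L$ on $\T$ and $\|H\|_{\mathcal W}\le2\delta$. Set
\[
E=e^{-4\delta}(P-P_-)e^{-H}G\in H^\infty .
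\]
On $\T$ we have $E=PGe^{-s}$ with a real function $0\le s\le8\delta$. Thus $Ee^{-i\psi}>0$ on $J$, and $-\log|E|=(1-\chi(\theta/\ell))u+s$ on $\T$. This gives the required upper bounds for $|E|$. Finally, $d\omega_{1-\sigma}\le C(\sigma/\ell)\,d\omega_{1-\ell}$ on $|\theta|\ge\ell/2$. The left-hand side of \eqref{eq:goal} is therefore at most $C(\sigma/\ell)u(1-\ell)+8\delta\le C\sqrt t/M$.
\end{proof}

\section{Contribution of the distant frequencies}\label{sec:far}

From now on we write $n=n(\xi)=\lfloor tv(\xi)\rfloor$ and $m=t(v(\xi)-v(\theta))$. For $Y\ge1$, set
\[
\Phi_{t,Y}(\xi)=\frac1{2\pi}\int_{|\theta-\xi|>Y\sigma}\log|A_n^t(z_\theta)|^2\cot\frac{\xi-\theta}2\,d\theta .
\]
This quantity involves the unknown solution at time $t$. We shall express it by the initial value. Let $\mathcal Mw$ be the Hardy-Littlewood maximal function of $w$, and set
\[
\Xi_\Lambda=\{\xi;\ |\cos\xi|\ge1/\Lambda,\ \mathcal Mw(\xi)+\mathcal Mw(\xi^*)\le\Lambda\}.
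\]
These sets increase to a set of full measure as $\Lambda\to\infty$. In this section the positive constants $c$ and $C$ depend only on $\Lambda$ and $\|w\|_1$.

Let $d$ be the distance from $\theta$ to $\{\xi,\xi^*\}$. Since $|m|=4t|\sin\frac{\theta-\xi}2\sin\frac{\theta-\xi^*}2|$, for $\xi\in\Xi_\Lambda$ we have
\begin{equation}
ctd\le|m|\le2td\le2t|\theta-\xi|,\qquad|\partial m/\partial\xi|\ge ct .
\label{eq:m}
\end{equation}
For fixed $\theta$, the map $\xi\mapsto m$ is at most two-to-one. Changing variables from $\xi$ to $m$ and using \eqref{eq:KT}, we get, for $\sigma\le S\le\pi$,
\begin{equation}
\int_{\Xi_\Lambda}\int_{\sigma<|\theta-\xi|\le S}\frac{|T_m(z_\theta)|}{|\theta-\xi|}\,d\theta\,d\xi\le C\int_0^{2tS}\frac{\tau(s)\,ds}{\max(\sqrt t,s)} .
\label{eq:tail}
\end{equation}

\begin{proposition}\label{prop:far}
For all sufficiently large $Y$,
\[
\limsup_{t\to\infty}\int_{\Xi_\Lambda}\bigl|\Phi_{t,Y}-2\varepsilon\nu\log Y-\Theta_t-\Omega_t\bigr|\,d\xi\le C/Y .
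\]
\end{proposition}

\begin{proof}
\textit{Step 1.} We replace $\log|A_n^t|^2$ by $1_{m<0}\,w+T_m$, all evaluated at $z_\theta$. With $k=\lceil m\rceil$, \eqref{eq:KT} bounds the difference by
\[
p_n^t+2p_k^0+|K_n^t-K_k^0| .
\]
This must be integrated against $d\theta\,d\xi/|\theta-\xi|$ over $\xi\in\Xi_\Lambda$, $|\theta-\xi|>Y\sigma$.

For fixed $\theta$, each value of $n$ or of $k$ is taken on a set of $\xi$ of measure at most $C/t$. By Lemma~\ref{lem:entropy}, the first two terms contribute at most
\[
\frac C{Y\sigma t}\int\frac{w(z_\theta)}\sigma\,d\theta\le\frac CY .
\]
Where $|\theta-\xi^*|\le Y\sigma$, the kernel is bounded and $|K_n^t-K_k^0|\le w(z_\theta)$. This region contributes $O(Y\sigma)$.

There remains the region $d>Y\sigma$. We apply Proposition~\ref{prop:transport} with $\theta_1=\theta$ and each of the integers $k_\pm=\lceil m\pm|m|/2\rceil$. In both cases $|m|/3\le M\le|m|\le4t$. By \eqref{eq:m}, $M\ge cY\sqrt t$ and $\ell$ is comparable to $d$. The integral in \eqref{eq:hyp} is thus at most $C(\mathcal Mw(\xi)+\mathcal Mw(\xi^*))$, and the proposition applies for large $Y$. Both $K_n^t$ and $K_k^0$ lie between $K^0_{k_+}-C\sigma/d$ and $K^0_{k_-}+C\sigma/d$. Hence
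\[
|K_n^t-K_k^0|\le C\frac\sigma d+\sum_{|j-m|\le|m|/2}e_j^0 .
\]
The first term contributes at most $C/Y$, because $|\theta-\xi|\ge d$. In the second term we fix $\theta$ and use $d\xi/|\theta-\xi|\le C|dm|/|m|$. A given $j$ occurs only for $2|j|/3\le|m|\le2|j|$. The contribution is therefore at most
\begin{equation}
C\int\sum_{|j|\ge N}e_j^0(z_\theta)\,d\theta,\qquad N=\lfloor cY\sqrt t\rfloor .
\label{eq:gap}
\end{equation}
For any integer $l$ with $N/2\le l<N$, Lemma~\ref{lem:entropy} gives
\[
\sum_{|j|\ge N}e_j^0\le K_N^0+w-K_{-l}^0\le T_N+|T_{-l}|+2p_{-l}^0 .
\]
Averaging over $l$, we bound \eqref{eq:gap} by $C\tau(N/2)+C/(N\sigma)\le o(1)+C/Y$.

\textit{Step 2.} We replace $w(z_\theta)$ by $w(e^{i\theta})$. Set $h(s)=1/s$ for $Y\sigma<s<1$ and $h(s)=0$ elsewhere in $(-\pi,\pi]$. The kernel which multiplies $w$ is $-2\varepsilon h(\varepsilon(\theta-\xi))$ plus a uniformly bounded function. Let $P_\sigma$ be the Poisson kernel for the radius $1-\sigma$. The bounded part is harmless, since $\|P_\sigma*w-w\|_1\to0$.

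We have $\|h(\cdot+s)-h\|_1\le C\log(1+|s|/\sigma)$, and so $\|P_\sigma*h-h\|_1\le C$. The operators of convolution with $P_\sigma*h-h$ are thus uniformly bounded on $L^1$. On a fixed trigonometric polynomial they are $O(\sigma\log t)$. Hence they tend to zero strongly. The same holds for $h(-\,\cdot)$, and the replacement costs $o(1)$.

\textit{Step 3.} We have arrived at $\Theta_t+\Omega_t$, except that the truncation is at $Y\sigma$ instead of $\sigma$. By \eqref{eq:tail}, the missing part of $\Omega_t$ has $L^1(\Xi_\Lambda)$ norm at most $C\sigma\int_0^{2Y\sqrt t}\tau(s)\,ds=o(1)$. The missing part of $\Theta_t$ is
\[
-\varepsilon\int_\sigma^{Y\sigma}\nu(\xi+\varepsilon s)\cot\frac s2\,ds .
\]
It tends to $-2\varepsilon\nu(\xi)\log Y$ in $L^1$, by the continuity of translations.
\end{proof}

\section{A model problem}

The solution of the model problem by parabolic cylinder functions is classical (\cite{Its, DZ}). We need it in our normalization, together with a uniqueness statement. Let $\mathcal H$ be the space $H^2(\D)$ carried to $\im\lambda>0$ by the Cayley transform. Its norm is that of $L^2(\mathbb R,d\lambda/\pi(1+\lambda^2))$. In this section $r,\nu,\kappa,\varepsilon,W$ stand for the values at a point where $0<|r|<1$ and $\kappa\ne0$. Set
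\[
\beta=(2\pi|\kappa|)^{-1/2}e^{i\varepsilon\pi/4}W .
\]

\begin{lemma}\label{lem:model}
Consider \eqref{eq:RH} in the upper half-plane with $\rho=re^{i\kappa\lambda^2/2}$.
\begin{enumerate}
\item[(i)] It has a solution $(A_*,B_*,\tilde A_*,\tilde B_*)$ consisting of entire functions bounded in $\im\lambda\ge0$. For some $c_*>0$ we have $A_*=c_*\lambda^{i\varepsilon\nu}(1+O(1/\lambda))$ uniformly as $\lambda\to\infty$ in $\im\lambda\ge0$. Moreover $\lambda B_*/A_*\to i\beta$ as $\im\lambda\to\infty$ with $\re\lambda$ bounded.
\item[(ii)] If $(A,B,\tilde A,\tilde B)\in\mathcal H^4$ is a solution and $B=o(A)$ along some vertical ray, then $A=\alpha A_*$ and $B=\bar\alpha B_*$ with $|\alpha|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $D_p$ be the parabolic cylinder function, and set $\mathcal D_p(\zeta)=e^{\zeta^2/4}D_p(\zeta)$. We use the following facts (\cite[\S\S9.24--9.25]{GR}):
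\begin{gather*}
\mathcal D_p'=p\mathcal D_{p-1},\qquad\mathcal D_p''=\zeta\mathcal D_p'-p\mathcal D_p,\\
D_p(\zeta)=e^{p\pi i}D_p(-\zeta)+\frac{\sqrt{2\pi}}{\Gamma(-p)}e^{(p+1)\pi i/2}D_{-p-1}(-i\zeta).
\end{gather*}
Also, $\mathcal D_p=\zeta^p(1+O(\zeta^{-2}))$ for $|\arg\zeta|\le\pi/2$. The same holds with an additional term $O(|\zeta^{-p-1}|)$ for $\pi/2\le|\arg\zeta|\le3\pi/4$.

First let $\kappa=1$. Since $|\Gamma(i\nu)|^2=\pi/(\nu\sinh\pi\nu)$, we have
\[
|\beta|^2=\nu,\qquad r\bar\beta=\sqrt{2\pi}\,e^{-\pi\nu/2}e^{\pi i/4}/\Gamma(-i\nu).
\]
Define
\begin{align*}
A_*&=e^{\pi\nu/4}\mathcal D_{i\nu}(e^{-3\pi i/4}\lambda),&B_*&=A_*'/\bar\beta,\\
\tilde A_*&=e^{-3\pi\nu/4}\mathcal D_{-i\nu}(e^{-\pi i/4}\lambda),&\tilde B_*&=-\tilde A_*'/\beta .
\end{align*}
Boundedness and the asymptotics, with $c_*=e^{\pi\nu}$, follow from the facts above. The connection formula with $p=i\nu$ is the complex conjugate of the first equation of \eqref{eq:RH}. Differentiating it and using $B_*'=i\lambda B_*+\beta A_*$, we get the second. On $\mathbb R$, the function $A_*\tilde A_*+B_*\tilde B_*=|A_*|^2-|B_*|^2$ has derivative zero. So this entire function is constant, and its limit at $i\infty$ is $1$.

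For $\kappa=-1$, apply $F(\lambda)\mapsto\overline{F(-\bar\lambda)}$ to the solution for $\bar r$ and $\kappa=1$. For general $\kappa$, replace $\lambda$ by $|\kappa|^{1/2}\lambda$. Then multiply $A_*$ and $\tilde B_*$ by $|\kappa|^{-i\varepsilon\nu/2}$, and $B_*$ and $\tilde A_*$ by $|\kappa|^{i\varepsilon\nu/2}$.

(ii) On $\mathbb R$, set $\alpha=A\bar A_*-\bar BB_*$ and $\alpha'=B\bar A_*-\bar AB_*$. By \eqref{eq:RH},
\begin{align*}
\alpha&=A\tilde A_*+\tilde BB_*,&\bar\alpha&=A_*\tilde A+\tilde B_*B,\\
\alpha'&=B\tilde A_*-\tilde AB_*,&\bar\alpha'&=A\tilde B_*-A_*\tilde B .
\end{align*}
These four functions belong to $\mathcal H$, so $\alpha$ and $\alpha'$ are constants. Solving for $A$ and $B$, we get $A=\alpha A_*+\bar\alpha'B_*$ and $B=\alpha'A_*+\bar\alpha B_*$. The condition on the ray forces $\alpha'=0$. The last equation of \eqref{eq:RH} then gives $|\alpha|=1$.
\end{proof}

\section{Scaling at a saddle point}\label{sec:scaling}

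Call a site $n$ \textit{$\Lambda'$-regular at time $t$} if
\[
\sum_{|k-n|\le L}|q_k(t)|^2\le\Lambda'L/t\quad\text{for all }L\ge1 .
\]
By the weak type maximal inequality on $\mathbb Z$, at most $C\tau(0)t/\Lambda'$ sites fail to be regular.

Fix an even function $\eta\in C_c^\infty(\mathbb R)$ with $\eta\ge0$, $\hat\eta\ge0$ and $\hat\eta(0)=\int\eta=1$. Set
\[
G_t(\xi)=\int\eta(\lambda)V_t(\xi+\sigma\lambda)\,d\lambda .
\]

\begin{proposition}\label{prop:local}
For almost every $\xi$ with $r(\xi)\ne0$, there are numbers $\delta_Y(\xi)$, tending to $0$ as $Y\to\infty$, with the following property. Fix $\Lambda'$, and let $t\to\infty$ along a sequence on which $n(\xi)$ is $\Lambda'$-regular. Then
\[
\limsup\bigl|G_t(\xi)-W(\xi)e^{-i\Phi_{t,Y}(\xi)+2i\varepsilon\nu\log Y}\bigr|\le\delta_Y(\xi).
\]
\end{proposition}

\begin{proof}
Let $\xi$ be a Lebesgue point of $r$ and of $1/a$ at which $\kappa\ne0$ and $0<|a|^{-2}=1-|r|^2<1$. It is enough to show that every sequence has a subsequence satisfying the inequality. We map the upper half-plane onto $\D$ by
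\[
z(\lambda)=e^{i\xi}\,\frac{1+i\sigma\lambda/2}{1-i\sigma\lambda/2},
\]
and we set $k(x)=n+\lfloor x/\sigma\rfloor$.

\textit{Step 1: a bound.}
By \eqref{eq:rec},
\begin{equation}
f_k=\frac{q_k+zf_{k+1}}{1+\bar q_kzf_{k+1}} .
\label{eq:Schur}
\end{equation}
Hence $\ath|f_k|\le\ath|q_k|+|z|\ath|f_{k+1}|$. We have $f_k(z)\to0$ as $k\to\infty$ by Lemma~\ref{lem:entropy}, and $\sup_{k,t}|q_k(t)|<1$. Iteration gives
\[
\ath|f_k(z)|\le C\sum_{j\ge0}|z|^j|q_{k+j}|\le C\Bigl(\frac1{1-|z|}\sum_{j\ge0}|z|^j|q_{k+j}|^2\Bigr)^{1/2}.
\]
Fix $X\ge1$ and $y\ge1$. For large $t$, regularity implies
\begin{equation}
|f_k(z(iy))|\le\tanh(C_Xy^{-1/2})\ \text{ if }|k-n|\le X/\sigma,\qquad\sum_{|k-n|\le X/\sigma}|q_k|\le C_X .
\label{eq:fbound}
\end{equation}
Here $C_X$ is independent of $y$ and $t$.

\textit{Step 2: convergence to the model.}
Fix $x$ and let $k=k(x)$. By \eqref{eq:split}, the positive harmonic function $\re[(1-f_kg_k)/(1+f_kg_k)]$ has the boundary value
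\[
\bigl(|a_{(-\infty,k)}|^2+|a_{[k,\infty)}|^2-1\bigr)/|a|^2 .
\]
This dominates the squared moduli of
\[
A_k/a,\quad e^{-i\varphi_k(\xi)}B_k/a,\quad\tilde A_k,\quad e^{i\varphi_k(\xi)}\tilde B_k,
\]
which belong to the Smirnov class. By \eqref{eq:fbound}, the harmonic function stays bounded at $z(i)$. So the four functions, composed with $z(\lambda)$, are bounded in $\mathcal H$. Along a subsequence they converge weakly, and hence locally uniformly.

Divide the two boundary equations of \eqref{eq:RH} by $\bar a$. They become real-linear relations among these four functions. The coefficients are formed from $1/a$, $\bar a/a$ and $e^{-i\varphi_k(\xi)}\rho_k$, and are bounded by $1$. They converge locally in measure in $\lambda$, because $\xi$ is a Lebesgue point. In particular
\[
e^{-i\varphi_k(\xi)}\rho_k(z(\lambda))\to r(\xi)e^{i\kappa\lambda^2/2-ix\lambda}=e^{-ix^2/2\kappa}\,r(\xi)e^{i\kappa(\lambda-x/\kappa)^2/2}.
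\]
The relations therefore pass to the weak limit. Since $a(z(\lambda))\to a(\xi)$ locally uniformly, so does the last equation of \eqref{eq:RH}. By \eqref{eq:fbound} and Lemma~\ref{lem:model}(ii), we have locally uniformly
\begin{equation}
\begin{aligned}
A_{k(x)}(z(\lambda))&\to\alpha(x)A_*(\lambda-x/\kappa),\\
e^{-i\varphi_{k(x)}(\xi)}B_{k(x)}(z(\lambda))&\to\overline{\alpha(x)}\,e^{-ix^2/2\kappa}B_*(\lambda-x/\kappa),
\end{aligned}
\label{eq:limit}
\end{equation}
with $|\alpha(x)|=1$. It follows that $|A_*|\ge1$ in the upper half-plane.

Fix a subsequence for $x=0$, and set $\alpha=\alpha(0)$. By \eqref{eq:rec} and \eqref{eq:fbound}, at the point $z(iy)$ we have $A_{k(x)}/A_n=1+O(y^{-1/2})+o(1)$. Letting $t\to\infty$ and then $y\to\infty$, we see that $\alpha(x)=\alpha$ for every further subsequence. So \eqref{eq:limit} holds along the fixed subsequence for all $x$, with $\alpha(x)=\alpha$.

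\textit{Step 3: the limit of $G_t$.}
Set $\tilde q_k=e^{-i\varphi_k(\xi)}q_k$, $F_k=e^{-i\varphi_k(\xi)}f_k(z(iy))$ and $\zeta=|z(iy)|=1-\sigma y+O(\sigma^2)$. Then \eqref{eq:Schur} reads
\[
\tilde q_k=F_k-\zeta F_{k+1}+\zeta\,\overline{\tilde q_k}\,F_kF_{k+1}.
\]
Sum this over $k(x_1)\le k<k(x_2)$. By \eqref{eq:fbound}, $\sum\tilde q_k=(1-\zeta)\sum F_k+O(y^{-1/2})$. By \eqref{eq:limit} and bounded convergence,
\[
(1-\zeta)\sum F_k\to\bar\alpha^2\int_{x_1}^{x_2}e^{-ix^2/2\kappa}\,y\,\frac{B_*}{A_*}(iy-x/\kappa)\,dx .
\]
Now let $y\to\infty$. We find that the integrals of $\sigma^{-1}\tilde q_{k(x)}$ over bounded intervals tend to those of $\bar\alpha^2\beta e^{-ix^2/2\kappa}$. Regularity gives $\int_{-X}^X|\sigma^{-1}\tilde q_{k(x)}|^2dx\le C\Lambda'X$ for all $X\ge1$. Hence the convergence also holds against Schwartz functions. We have $G_t(\xi)=\sum_k\tilde q_kh_t(\sigma(k-n))$, where
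\[
h_t(x)=\int\eta(\lambda)e^{ix\lambda-i[\varphi_n(\xi+\sigma\lambda)-\varphi_n(\xi)]}d\lambda\ \to\ h(x)=\int\eta(\lambda)e^{ix\lambda-i\kappa\lambda^2/2}d\lambda
\]
in the Schwartz space. The Fresnel integral yields
\begin{equation}
G_t(\xi)\to\bar\alpha^2\beta\int e^{-ix^2/2\kappa}h(x)\,dx=\bar\alpha^2\beta\sqrt{2\pi|\kappa|}\,e^{-i\varepsilon\pi/4}=\bar\alpha^2W(\xi).
\label{eq:Glimit}
\end{equation}

\textit{Step 4: the value of $\alpha$.}
The function $\log A_n((1-\sigma)z)$ is analytic near $\overline\D$ and real at $0$. Therefore
\[
2\arg A_n(z_\xi)=\Phi_{t,Y}(\xi)+\frac1{2\pi}\,\mathrm{p.v.}\!\int_{|\theta-\xi|<Y\sigma}\log|A_n(z_\theta)|^2\cot\frac{\xi-\theta}2\,d\theta .
\]
By \eqref{eq:limit}, $A_n(z_{\xi+\sigma x})\to\alpha A_*(x+i)$ in a complex neighborhood of $[-Y,Y]$. So the last term tends to
\[
-\frac2\pi\,\mathrm{p.v.}\!\int_{-Y}^Y\log|A_*(x+i)|\frac{dx}x=2\arg A_*(i)-\frac2\pi\int_0^\pi\arg A_*(i+Ye^{is})\,ds .
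\]
The equality is Cauchy's theorem for $x^{-1}\log A_*(x+i)$ in the upper half-disc. Modulo $2\pi$, we conclude from Lemma~\ref{lem:model}(i) that
\[
\Phi_{t,Y}(\xi)\to2\arg\alpha+\frac2\pi\int_0^\pi\arg A_*(i+Ye^{is})\,ds=2\arg\alpha+2\varepsilon\nu\log Y+O(1/Y).
\]
The last error depends only on $A_*$ and $Y$. Together with \eqref{eq:Glimit}, this proves the proposition.
\end{proof}

\section{Reconstruction and proof of Theorem~\ref{thm:main}}\label{sec:reconst}

\subsection{The Fourier profile}

Let $t\to\infty$ along an arbitrary sequence. Fix $\Lambda$ and $\Lambda'$. Let $Z_t$ be the set of $\xi\in\Xi_\Lambda$ such that $r(\xi)\ne0$ and $n(\xi)$ is $\Lambda'$-regular. Proposition~\ref{prop:local} and Fatou's lemma give
\[
\lim_{Y\to\infty}\limsup_{t\to\infty}\int_{Z_t}\min\Bigl(1,\bigl|G_t-We^{-i\Phi_{t,Y}+2i\varepsilon\nu\log Y}\bigr|\Bigr)d\xi=0 .
\]
Combining this with Proposition~\ref{prop:far}, we see that $1_{Z_t}(G_t-U_t)\to0$ in measure. The irregular sites account for a subset of $\Xi_\Lambda$ of measure at most $C\Lambda/\Lambda'$. Let $\Lambda'\to\infty$ and then $\Lambda\to\infty$. It follows that $G_t-U_t\to0$ in measure on $\{w>0\}$.

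The Fourier coefficients of $G_t$ are $\hat\eta(\sigma k)\hat V_t(k)$, and $0\le\hat\eta\le1$. By the conservation law,
\begin{equation}
\|G_t\|_2^2\le\|V_t\|_2^2=\sum|q_k(t)|^2\le\tau(0)=\|w\|_1=\|U_t\|_2^2 .
\label{eq:norms}
\end{equation}
On $\{w>0\}$, the functions $G_t\bar U_t/\sqrt w$ are bounded in $L^2$ and tend to $\sqrt w$ in measure. Hence they converge weakly, and $\langle G_t,U_t\rangle\to\|w\|_1$. With \eqref{eq:norms}, this gives $\|G_t-U_t\|_2\to0$. Using \eqref{eq:norms} again,
\begin{equation}
\|V_t-G_t\|_2^2=\sum_k(1-\hat\eta(\sigma k))^2|\hat V_t(k)|^2\le\|V_t\|_2^2-\|G_t\|_2^2\to0 .
\label{eq:conc}
\end{equation}
This proves \eqref{eq:Fourier}.

\subsection{Return to the lattice}

Set $(\mathcal L_tU)(x)=(2\pi)^{-1}\int e^{i\varphi_{\lfloor x\rfloor}(\theta)}U(\theta)\,d\theta$, so that $\mathcal L_tV_t(x)=q_{\lfloor x\rfloor}(t)$. The operators $\mathcal L_t$ and $\mathcal S_t$ are uniformly bounded from $L^2(\T)$ to $L^2(\mathbb R)$. It remains to prove that $(\mathcal L_t-\mathcal S_t)V_t\to0$.

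Fix $0<\delta<1$. Since $\sup_{|s|\ge\delta}\hat\eta(s)<1$, \eqref{eq:conc} allows us to replace $V_t$ by its Fourier partial sum $P$ of degree $\lfloor\delta/\sigma\rfloor$. Since $|V_t|\to\sqrt w$ in $L^2$, small neighborhoods of $\pm\pi/2$ can be cut off at an arbitrarily small cost. Thus we consider $U=\chi_1P$, where $\chi_1$ is a fixed smooth function supported in the interior of a compact arc $J$ on which $\kappa\ne0$. For large $t$ we have $\|U^{(j)}\|_2\le C(\delta/\sigma)^j$ for $j=0,1,2$.

If $x\notin tv(J)$, then $\mathcal S_tU(x)=0$, and two integrations by parts give $|\mathcal L_tU(x)|\le Ct/(t+|x|)^2$. This is $O(\sigma)$ in $L^2(dx)$.

Let $x=tv(\xi)$ with $\xi\in J$. Write $\theta=\xi+s$, and split the integral by means of $\chi(s/(Y\sigma))$. On the outer part we have $|\varphi'_{\lfloor x\rfloor}|\ge ct|s|$. Two integrations by parts bound this part by
\[
Ct^{-2}\sum_{j=0}^2\int_{|s|>Y\sigma/2}|U^{(j)}(\xi+s)|\,|s|^{j-4}ds .
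\]
By Minkowski's inequality, its norm in $L^2(d\xi)$ is at most $C\sigma/Y$. In the inner part, replacing $U(\xi+s)$ by $U(\xi)$ costs at most $C\sigma Y^2\delta$ in the same norm. What is left is
\[
\frac\sigma{2\pi}U(\xi)e^{i\varphi_{\lfloor x\rfloor}(\xi)}\Bigl(\int\chi(\lambda/Y)e^{i\kappa\lambda^2/2}d\lambda+o(1)\Bigr).
\]
The integral is $(2\pi/|\kappa|)^{1/2}e^{i\varepsilon\pi/4}+O(1/Y)$, uniformly on $J$. Since $|dx|=t|\kappa|\,d\xi$,
\[
\limsup_{t\to\infty}\|(\mathcal L_t-\mathcal S_t)U\|_{L^2(\mathbb R)}\le C(1/Y+Y^2\delta).
\]
Letting $\delta\to0$ and then $Y\to\infty$, we obtain \eqref{eq:physical}. \qed

\section{The logarithmic phase and proof of Theorem~\ref{thm:sharp}}\label{sec:log}

\subsection{Sufficient conditions}

By dominated convergence, a change of phase which tends to $0$ in measure changes $U_t$ by $o(1)$ in $L^2$. By \eqref{eq:tail},
\[
\int_{\Xi_\Lambda}|\Omega_t|\,d\xi\le C\sigma\int_0^{\sqrt t}\tau(s)\,ds+C\tau(\sqrt t)\log t .
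\]
This proves (i).

The hypothesis of (ii) implies that of (i). In view of \eqref{eq:ThetaPsi}, we need only show that $\Psi_t$ is Cauchy in measure. For $t'>t$ and $\sigma'=t'^{-1/2}$, set
\[
L^\pm h=\int_{\sigma'}^\sigma\bigl(h(\cdot\pm s)-h\bigr)\cot\frac s2\,ds .
\]
Then
\begin{equation}
\Psi_{t'}-\Psi_t=-\frac\varepsilon{2\pi}L^\varepsilon w\quad\text{wherever }|\xi-\xi^*|>\sigma .
\label{eq:increment}
\end{equation}
For a trigonometric polynomial $h$ of degree $N$, Bernstein's inequality gives
\begin{equation}
\|L^\pm h\|_p\le C\log(1+N\sigma)\|h\|_p\qquad(p=1,2).
\label{eq:Bernstein}
\end{equation}

Set $N_j=2^{2^j}$ and $w_j=\log|a_{(-N_j,N_j)}|^2$ at $t=0$. The matrix \eqref{eq:product} and its inverse both have the norm $\exp(\ach|a_I|)$. By submultiplicativity, on $\T$ we have
\[
|w-w_j|\le2\ach|a_{(-\infty,-N_j]}|+2\ach|a_{[N_j,\infty)}|\le C(\sqrt{u_j}+u_j),
\]
where $u_j=\log|a_{(-\infty,-N_j]}\,a_{[N_j,\infty)}|^2$ and $\|u_j\|_1=\tau(N_j)$. Since $a_{(-N_j,N_j)}$ is a polynomial of degree at most $2N_j$, factorizing it gives $|\hat w_j(k)|\le2N_j/|k|$. So $w_j$ is within $C/N_j$ in $L^2$ of a trigonometric polynomial $P_j$ of degree $N_j^4=N_{j+2}$. Separating the sets $\{u_j\le1\}$ and $\{u_j>1\}$, we obtain
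\[
w=P_j+x_j+y_j,\qquad\|x_j\|_2^2+\|y_j\|_1\le\delta_j:=C\bigl(\tau(N_j)+N_j^{-2}\bigr).
\]
The hypothesis of (ii) implies $\sum4^j\delta_j<\infty$.

Let $\Pi_j$ be the de la Vall\'ee Poussin mean which fixes polynomials of degree $N_{j+2}$ and has values of degree at most $2N_{j+2}$. The operators $\Delta_j=\Pi_{j+1}-\Pi_j$ are uniformly bounded on $L^1$ and $L^2$, and $\Delta_jP_j=0$. Each frequency occurs in the ranges of at most two of them. Hence $w=\Pi_0w+\sum_j\Delta_j(x_j+y_j)$ in $L^1$, and
\[
\|L^\pm w\|_1\le\|L^\pm\Pi_0w\|_1+\Bigl(2\sum_j\|L^\pm\Delta_jx_j\|_2^2\Bigr)^{1/2}+\sum_j\|L^\pm\Delta_jy_j\|_1 .
\]
By \eqref{eq:Bernstein}, the $j$-th term of either series is at most $C4^j\delta_j$. Every term tends to $0$ as $t\to\infty$, uniformly in $t'>t$. Thus $\|L^\pm w\|_1\to0$, and (ii) follows from \eqref{eq:increment}.

\subsection{Optimality}

In both examples $R_n(0)=\gamma_j$ for $n=N_j$ and $R_n(0)=0$ otherwise. Here $N_1<N_2<\cdots$ are positive integers, chosen so large that $\gamma_1\le1/2$ and $\gamma_{j+1}\le\gamma_j^2$. Then $R(0)\in\ell^1$, and all the products \eqref{eq:product} at $t=0$ are uniformly bounded.

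For (iii), take $\gamma_j=(\log N_j)^{-1/2}$, so that $\tau(N)=O(1/\log N)$. Let $t=N_j/4$, and fix $\xi$ with $\kappa\ne0$. We always have $m\le N_j$, and $T_m=0$ for $m<0$. For $N_{j-1}<m\le N_j$, \eqref{eq:rec} gives $T_m=\gamma_j^2+O(\gamma_j^3)$ uniformly in $\D$. Since $N_{j-1}=o(\sqrt t)$, the range $0\le m\le N_{j-1}$ meets $|\theta-\xi|>\sigma$ only in a shrinking neighborhood of $\xi^*$. It contributes $o(1)$. Therefore
\[
\Omega_t(\xi)=\frac{\gamma_j^2}{2\pi}\,\varepsilon\log(t\kappa^2)+O(\gamma_j^3\log t)+o(1)\to\frac\varepsilon{2\pi}.
\]
As $e^{-i\varepsilon/2\pi}\ne1$ and $w\not\equiv0$, (iii) follows from \eqref{eq:Fourier}.

For (iv) we use the mechanism found in \cite{Ch}: a bump of height $\gamma$ at the distance $N$ moves the phase by an amount of order $\gamma\log N$. Take $\gamma_j=1/\log N_j$. Then (i) applies. Let $w_j$ and $h_j$ now denote $\log|a_I|^2$ and $\bar b_I/a_I$ for $I=[0,N_j)$. They are smooth on $\T$ and depend only on $N_1,\dots,N_{j-1}$. We can therefore choose $N_j$ so that also
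\[
\varpi(N_j)\gamma_j\le2^{-j},\qquad\|w_j\|_{C^1}+\|h_j\|_{C^1}\le N_j^{1/4}.
\]
By \eqref{eq:split}, uniformly on $\T$,
\[
w=w_j+2\gamma_j\re(z^{N_j}h_j)+O(\gamma_j^2),\qquad h_j\to h:=\bar b/a .
\]
Let $t=N_j$ and $t'=N_j^2$. The operators $L^\pm$ have norm $O(\log N_j)$ on $L^\infty$, and $L^\pm z^{N_j}=-(\log N_j+O(1))z^{N_j}$. By the $C^1$ bounds, $L^\pm w_j$ and $L^\pm(z^{N_j}h_j)-h_jL^\pm z^{N_j}$ are $O(N_j^{-1/4})$. Now \eqref{eq:increment} gives
\[
\Psi_{t'}-\Psi_t=\frac\varepsilon\pi\re(z^{N_j}h)+o(1).
\]
The main term has modulus at most $1/\pi$. By the Riemann-Lebesgue lemma,
\[
\int w\,\bigl(\re(z^{N_j}h)\bigr)^2d\xi\to\frac12\int w|r|^2d\xi>0 .
\]
Hence $\|We^{-i\Psi_{t'}}-We^{-i\Psi_t}\|_2$ stays away from $0$. By \eqref{eq:Fourier} and \eqref{eq:ThetaPsi}, $t^{-i\varepsilon\nu}V_t$ is not Cauchy in $L^2$. \qed

\end{document}
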